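\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{para}{\bf \thepara.} }
\newtheorem{Proposition}[para]{Proposition}
\newtheorem{Lemma}[para]{Lemma}
\newtheorem{Theorem}[para]{Theorem}

\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\pj}{\mathbf P}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}

\title{Calabi-Yau manifolds that are bounded by their monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a Calabi-Yau manifold with a toric degeneration has a
polarization whose degree is bounded in terms of its dimension and one
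number attached to the monodromy. The same holds for a class of
semistable degenerations. This is a mirror counterpart of Matsusaka's
theorem. Among such degenerations, the Fourier-Mukai partners and the
Hodge-theoretic partners of a given family have finitely many
deformation types.
\end{abstract}

\section*{Introduction}

\para\label{thm:main}
A {\em Calabi-Yau manifold} will be a smooth, connected, complex
projective variety $X$ with $\omega_X\cong\cO_X$ and $H^2(X,\cO_X)=0$.
Let $\cX\to\Delta$ be a flat projective family over the disc whose
fibers $X_t$, $t\ne0$, are Calabi-Yau manifolds of dimension $n\ge3$.
Let $N$ be the logarithm of the unipotent part of the monodromy. When
$N^n\neq0$ we set
\[
\kappa(\cX)=\min\Big\{\,\Big|\int_{X_t}N^n\alpha\cup\alpha\Big|\;:\;
\alpha\in H^n(X_t,\Z),\ N^n\alpha\ne0\Big\}.
\]
Our main result is the following.
\medskip

\noindent{\bf Theorem.} {\it For all $n\ge 3$ and $\kappa>0$ there is a
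number $d(n,\kappa)$ with the following property. Suppose that
$\cX\to\Delta$ is either
\begin{enumerate}
\item a toric degeneration in the sense of Gross and Siebert, or
\item a semistable maximal degeneration in which the polarization and
  the line bundles of the components of $X_0$ are torsion on every open
  stratum. This holds whenever the open strata have finite Picard
  groups.
\end{enumerate}
Then $N^n\ne0$. If $\kappa(\cX)\le\kappa$, then for small $t$ the fiber
$X_t$ has an ample line bundle $H$ with $H^n\le d(n,\kappa)$. In
particular these fibers belong to finitely many deformation types.}
\medskip

\noindent
No bound is assumed on the degree of the given polarization, on the
Betti numbers, or on the geometry of the components of $X_0$.

\para
One motivation comes from derived categories. C\u ald\u araru~\cite{Cal}
asked for derived equivalent Calabi-Yau threefolds that are not
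birational, and related this to the Torelli problem. Examples were
found by Borisov--C\u ald\u araru~\cite{BC} and Kuznetsov~\cite{Kuz}.
Deformation equivalent examples, which disprove the birational Torelli
statement, appear in~\cite{OR} and~\cite{BCP}. Uniqueness thus fails,
and it is natural to ask about finiteness.

\para\label{que}
{\bf Question.} {\em Does the derived category of a Calabi-Yau
manifold, or its polarized integral Hodge structure, determine it up to
finitely many possibilities?}

\para
For derived categories this is a case of a conjecture of
Kawamata~\cite{Kaw}. The set of partners is always
countable~\cite{AT}, and it can be infinite for rational
threefolds~\cite{Les}. For Calabi-Yau manifolds a basic difficulty is
that neither invariant visibly bounds the degree of a polarization.
Indeed, the two threefolds of~\cite{BC} have Picard number one and
degrees $42$ and $14$.

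The boundedness theorems known to us use other information: a
fibration~\cite{Gro},~\cite{EFGMS}, the cubic form and second Chern
class of a threefold~\cite{Wil},~\cite{Li}, or a non-collapsed
metric~\cite{DL}. Theorem~\ref{thm:main} uses a number that is
controlled both by the variation of Hodge structure and by the family
of derived categories.

\para\label{cor}
{\bf Corollary.} {\it Fix a family $\cX\to\Delta$ of Calabi-Yau
$n$-folds, with arbitrary central fiber. Consider the degenerations
$\cY\to\Delta$ of type {\rm(1)} or {\rm(2)} for which either
\begin{enumerate}
\item[(a)] the local systems $H^n(X_t,\Z)$ and $H^n(Y_t,\Z)$ on the
  punctured disc $\Delta^*$ are isometric modulo torsion, or
\item[(b)] a perfect complex on $\cX\times_{\Delta^*}\cY$ induces
  equivalences $\mathbf D(X_t)\cong\mathbf D(Y_t)$.
\end{enumerate}
Then the manifolds $Y_t$ belong to finitely many deformation types.}

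\para
This falls short of answering Question~\ref{que}. We assume that the
partner has a model of type (1) or (2), and we do not deduce this from
(a) or (b). The model must also exist over the given disc, or over a
cover of bounded degree, since a base change of degree $k$ multiplies
$\kappa$ by $k^n$.

\para
A second motivation is mirror symmetry, which predicts that
$\kappa(\cX)$ is the degree of a polarization on the mirror of $X_t$.
By Matsusaka's theorem there are finitely many families of mirrors of
bounded degree. Theorem~\ref{thm:main} is the corresponding statement
on the original side. The proof does not construct a mirror. It rests
on the following finiteness theorem for the affine manifolds that serve
as bases of Strominger-Yau-Zaslow fibrations.

\para\label{thm:trop}
{\bf Theorem.} {\it Fix $n\ge2$ and $V>0$.
\begin{enumerate}
\item Only finitely many closed, positive, integral tropical
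  $n$-manifolds of normalized volume at most $V$ admit a polarization.
\item Consider all semistable maximal degenerations of $n$-folds with
  at most $V$ zero-dimensional strata. The intersection numbers of the
  components of $X_0$ with its one-dimensional strata are bounded in
  terms of $n$ and $V$.
\end{enumerate}}

\noindent
Part (2) needs no assumption on Picard groups. The numbers it bounds
determine the integral affine structure on the dual complex away from
codimension two~\cite{NXY}.

The closest earlier results concern special geometries. For flat tori
there is Voronoi's finiteness theorem for Delaunay
decompositions~\cite{Vor}. For K3 surfaces, Miranda and
Morrison~\cite{MM} normalize the self-intersections of the double
curves by flops. Friedman and Scattone~\cite{FS} read the number of
triple points from the monodromy.

\para
Section~\ref{sec:one} recalls the two kinds of degenerations.
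Section~\ref{sec:two} proves Theorem~\ref{thm:trop} and constructs the
polarization. The given polarization is used there only to put the
one-dimensional strata in order and to know that certain cones are
nonempty. Section~\ref{sec:three} bounds the volume by the monodromy
and finishes the proofs.

\section{Preliminaries}\label{sec:one}

\para\label{def:trop}
We follow Gross and Siebert~\cite{GS}. A closed {\em integral tropical
manifold} is a closed $n$-manifold $B$ obtained by gluing finitely many
lattice polytopes along faces by integral affine isomorphisms, together
with a fan structure at each vertex $v$. The fan structure identifies
the tangent cones of the cells at $v$, compatibly with their lattices,
with the cones of a complete fan $\Sigma_v$ in $\Z^n$. For each cell
$\tau$, the quotient fan $\Sigma_\tau=\Sigma_v/\tau$ is required to be
independent of the vertex $v$ of $\tau$.

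A cell may be glued to itself, so incidences between cells are always
counted with multiplicity. We write $\Lambda_\tau$ for the tangent
lattice of $\tau$, and $X_\tau$ for the toric variety of $\Sigma_\tau$.
The {\em normalized volume} is $V(B)=n!\sum_\sigma\vol(\sigma)$, where
$\sigma$ runs over the maximal cells.

\para\label{def:pos}
Let $\rho$ be a cell of codimension one, lying between maximal cells
$\sigma_+$ and $\sigma_-$. Choose $u_\pm\in\Lambda_{\sigma_\pm}$
pointing into $\sigma_\pm$ and generating
$\Lambda_{\sigma_\pm}/\Lambda_\rho$. The fan structure at a vertex $v$
of $\rho$ allows us to add these vectors:
\[
u_++u_-=m_{\rho,v}\in\Lambda_\rho .
\]
The vector $m_{\rho,v}$ determines how the two cones fit together in
$\Sigma_v$. Hence the glued polytopes and the vectors $m_{\rho,v}$
determine $B$.

The manifold $B$ is {\em positive} if
\[
m_{\rho,v'}-m_{\rho,v}\in\R_{\ge0}\,(v'-v)
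\]
for every $\rho$ and every edge $[v,v']$ of $\rho$. This is the
positivity of affine monodromy of~\cite[\S1.5]{GS}.

A {\em polarization} of $B$ is a choice of ample line bundles on the
varieties $X_v$ whose degree on each curve $X_\rho$ is independent of
the vertex $v$ of $\rho$. Equivalently, it is a strictly convex,
integral, multivalued piecewise linear function. It determines an ample
line bundle on every $X_\tau$.

\para\label{def:toric}
A {\em toric degeneration} is a flat projective family
$f:\cX\to\Delta$ with normal total space and the following properties.
The fiber $X_0$ is reduced and Gorenstein with trivial dualizing sheaf,
and it is obtained by gluing toric varieties along their toric
boundaries. Outside a closed subset of relative codimension at least
two that contains no toric stratum, $f$ is locally a monomial on a
toric variety, vanishing to order one on each toric divisor.

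We use the following results of~\cite[\S2.3 and \S4]{GS}.
\begin{enumerate}
\item[(i)] The dual intersection complex $B$ is a positive integral
  tropical manifold. The $X_\tau$ are the normalized strata of $X_0$,
  and a relatively ample line bundle induces a polarization of $B$.
\item[(ii)] Near the point $X_\sigma$, for a maximal cell $\sigma$, the
  space $\cX$ is the toric variety of the cone over
  $\sigma\times\{1\}$, and $f$ is the last coordinate character.
\item[(iii)] $H^i(X_0,\cO_{X_0})\cong H^i(B,\C)$.
\item[(iv)] A compatible system of isomorphism classes of line bundles
  on the strata comes from a line bundle on $X_0$ if an obstruction in
  $H^2(B,\C^*)$ vanishes. The obstruction is multiplicative under
  tensor product.
\end{enumerate}
The cocycle in (iv) measures the failure of chosen restriction
isomorphisms to commute.

\para\label{def:ss}
A {\em semistable maximal degeneration} is a flat projective family
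with $\cX$ smooth and $\omega_\cX$ trivial, such that $X_0=\sum Y_i$ is
a reduced simple normal crossings divisor with a zero-dimensional
stratum. A stratum is a connected component of an intersection of some
of the $Y_i$. We write $B$ for the dual complex and $V(B)$ for the
number of zero-dimensional strata.

For a stratum $Z$, let $D_Z$ be the union of the smaller strata inside
it. The corresponding open stratum is $Z\setminus D_Z$. Adjunction
gives $K_Z+D_Z\sim0$. Every stratum contains a zero-dimensional
one~\cite[4.40]{Kol} and is rationally connected~\cite{KX}.

It follows that the one-dimensional strata are copies of $\pj^1$ with
two boundary points. The two-dimensional strata are rational surfaces
whose boundary is a cycle. Numerically equivalent line bundles on a
stratum are isomorphic.

Statement (ii) holds with $\sigma$ the standard simplex. Statements
(iii) and (iv) follow from the Mayer-Vietoris resolutions of
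$\cO_{X_0}$ and $\cO_{X_0}^*$.

\para
As an illustration, degenerate a quartic surface to four planes. Then
$B$ is the boundary of a tetrahedron, with $V(B)=4$, and each
$\Sigma_v$ is the fan of $\pj^2$. Let $\rho=[v,v']$, and let $u_\pm$
join $v$ to the two remaining vertices. Then $m_{\rho,v}=-(v'-v)$ and
$m_{\rho,v'}=3(v'-v)$. The difference $4(v'-v)$ records the four nodes
of the total space on the corresponding line.

\section{A proof of boundedness}\label{sec:two}

\para
Bounding the volume leaves finitely many possibilities for the cells
and for their gluing. It does not obviously bound the fans: the
Hirzebruch surfaces all have four smooth cones.

We bound the self-intersection of each one-dimensional stratum inside
each two-dimensional stratum. A curve that is very negative on one
surface must be very positive on another. On that second surface its
degree exceeds the degrees of all the other boundary curves. This
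allows an induction on the degree.

\begin{Lemma}\label{lem:surf}
Let $S$ be a smooth projective rational surface, let
$D_1+\dots+D_r\in|-K_S|$ be a cycle of $r\ge2$ smooth rational curves,
and let $L$ be nef and big. Then $\sum D_i^2\le5$. If $D_1^2\ge3$, then
$L\cdot D_i<L\cdot D_1$ for all $i\ne1$.
\end{Lemma}

\begin{proof}
The first claim follows from $\sum D_i^2+2r=K_S^2\le9$.

Suppose that $D_1^2\ge3$. Since $H^1(S,\cO_S)=0$, we have
$h^0(S,D_1)=D_1^2+2\ge5$. For $i\ne1$ we have $D_1\cdot D_i\le2$, so
$h^0(D_i,\cO(D_1))\le3$. Therefore $h^0(S,D_1-D_i)\ge2$. The linear
system $|D_1-D_i|$ has a nonzero moving part, and $L$ is positive on
it. As $L$ is nonnegative on the fixed part, $L\cdot(D_1-D_i)>0$.
\end{proof}

\begin{Lemma}\label{lem:order}
Consider finitely many objects $\rho$ and $\tau$, and at most $c$
incidences $(\rho,\tau)$ between them. Each $\rho$ has a real number
$\deg\rho$. Each incidence has a real number $s(\rho,\tau)$ and a weight
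$1\le w(\rho,\tau)\le c$. Assume that
\begin{enumerate}
\item[(S1)] $\sum_\tau w(\rho,\tau)\,s(\rho,\tau)\ge-c$ for every $\rho$;
\item[(S2)] $\sum_\rho s(\rho,\tau)\le c$ for every $\tau$;
\item[(S3)] if $s(\rho,\tau)\ge3$, then $\deg\rho'<\deg\rho$ for every
  other incidence $(\rho',\tau)$.
\end{enumerate}
Then all the $|s(\rho,\tau)|$ are bounded in terms of $c$ alone.
\end{Lemma}

\begin{proof}
List the $\rho$ that occur in incidences in order of nondecreasing
degree. Suppose that $|s(\rho',\tau)|\le M$ for all $\rho'$ preceding
$\rho$. For the first $\rho$ we take $M=0$.

For an incidence $(\rho,\tau)$, either $s(\rho,\tau)<3$, or by (S3) all
other incidences at $\tau$ involve predecessors of $\rho$. In the second
case (S2) gives $s(\rho,\tau)\le c+cM$. In both cases
\[
s(\rho,\tau)\le M':=3+c+cM .
\]
This holds for every $\tau$, so (S1) gives
$s(\rho,\tau)\ge-c-c^2M'$. The induction ends after at most $c$ steps.
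\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trop}]
We begin with (2). A zero-dimensional stratum lies on fewer than
$2^{n+1}$ strata, so there are at most $2^{n+1}V$ strata in all. Let
$\rho$ run over the one-dimensional strata and $\tau$ over the
two-dimensional ones. Let $s(\rho,\tau)$ be the self-intersection of
$\rho$ on $\tau$, and let $\deg\rho$ be the degree with respect to the
polarization.

A curve $\rho$ lies on $n$ components $Y_i$ and on $n$ surfaces $\tau$.
The numbers $s(\rho,\tau)$ are the corresponding numbers
$Y_i\cdot\rho$. The remaining components meet $\rho$ transversally, in
two points altogether. Since $X_0\cdot\rho=0$,
\[
\sum_\tau s(\rho,\tau)=-2 .
\]
This is (S1). Lemma~\ref{lem:surf} gives (S2) and (S3), so
Lemma~\ref{lem:order} proves (2).

We turn to (1). There are finitely many lattice $n$-polytopes of
bounded volume up to integral affine isomorphism~\cite{LZ}. Two
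polytopes admit finitely many isomorphisms between their faces. We may
therefore fix the glued polytopes and the vectors $u_\pm$
of~(\ref{def:pos}). It remains to bound the $m_{\rho,v}$. All constants
below depend only on the data just fixed.

Let $\tau$ be a facet of a cell $\rho$ of codimension one. Let
$\lambda_\tau$ be the primitive linear form on $\Lambda_\rho$ that is
minimized on $\rho$ along $\tau$. Set
\[
a(\rho,\tau)=\lambda_\tau(m_{\rho,v}),\qquad v\text{ a vertex of }\tau .
\]
By positivity, $m_{\rho,v}$ changes along an edge of $\tau$ by a vector
parallel to $\tau$. Thus $a(\rho,\tau)$ does not depend on $v$.

Fix any vertex $v_0$ of $\rho$. There is a path of edges from $v_0$ to a
vertex of $\tau$ along which $\lambda_\tau$ decreases. By positivity,
$\lambda_\tau(m_{\rho,v})$ does not increase along this path. Hence
\[
a(\rho,\tau)\le\lambda_\tau(m_{\rho,v_0}).
\]
Since $\rho$ is bounded, we can fix positive integers $w(\rho,\tau)$
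with $\sum_\tau w(\rho,\tau)\lambda_\tau=0$. Summing gives
\begin{equation}\label{eq:pos}
\sum_\tau w(\rho,\tau)\,a(\rho,\tau)\le0 .
\end{equation}

Let $S_\tau$ be the minimal resolution of the toric surface $X_\tau$.
Define $s(\rho,\tau)$ to be the self-intersection of the strict
transform of $X_\rho$ on $S_\tau$. Each two-dimensional cone of
$\Sigma_\tau$ is determined by a maximal cell, and so is its minimal
resolution.

Let $e$ be the primitive generator of the ray of $\Sigma_\tau$
corresponding to $\rho$. Its neighbors in the fan of $S_\tau$ are
$\bar u_++q_+e$ and $\bar u_-+q_-e$. Here $\bar u_\pm$ are the images
of $u_\pm$, and the integers $q_\pm$ depend only on the fixed data. As
$\bar u_++\bar u_-=a(\rho,\tau)\,e$, we obtain
\begin{equation}\label{eq:sa}
s(\rho,\tau)=-a(\rho,\tau)-q_+-q_- .
\end{equation}
Now~(\ref{eq:pos}) and~(\ref{eq:sa}) give (S1).

Apply Lemma~\ref{lem:surf} to $S_\tau$, its toric boundary, and the
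pullback of a polarization of $B$. The number of exceptional curves and
their self-intersections are fixed, so the first part of the lemma
gives (S2). The second part gives (S3).

By Lemma~\ref{lem:order} and~(\ref{eq:sa}), the integers $a(\rho,\tau)$
are bounded. The forms $\lambda_\tau$ with $v\in\tau$ span the dual of
$\Lambda_\rho\otimes\Q$, so these integers determine $m_{\rho,v}$.
\end{proof}

\para
The existence of a polarization is essential. Cut
$\R^2/(\Z\oplus2\Z)$ into two horizontal strips of height one.
Triangulate each with two standard triangles, and shear one
triangulation by an integer $k$. These tropical manifolds are positive
and have normalized volume $4$, but their numbers $s(\rho,\tau)$ are
unbounded as $k$ grows.

To pass from affine data to ample line bundles in the semistable case,
we need the following consequence of Mori's cone theorem.

\begin{Lemma}\label{lem:ample}
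Let $Z$ be smooth and projective of dimension $d$, and let
$D=\sum D_j\in|-K_Z|$ be a simple normal crossings divisor. Assume that
the span of the $D_j$ contains an ample class. Let $\ell$ be a class
which is ample on each $D_j$, and positive on each curve
$C\not\subset D$ with $D\cdot C\le d+1$. Then $\ell$ is ample.
\end{Lemma}

\begin{proof}
Let $Q$ be the closed cone generated by the curves not contained in $D$.
Then $\overline{NE}(Z)$ is the sum of $Q$ and the images of the cones
$\overline{NE}(D_j)$. This sum is closed, because an ample class is
positive on the nonzero elements of all these cones.

An extremal ray $\R_{\ge0}z$ of $\overline{NE}(Z)$ lies in one of the
summands. If it comes from some $D_j$, then $\ell\cdot z>0$. If it lies
in $Q$, then all the numbers $D_j\cdot z$ are nonnegative. They cannot
all vanish, since the span of the $D_j$ contains an ample class. Hence
$K_Z\cdot z<0$.

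By the cone theorem~\cite{Mor}, the ray is then spanned by a curve $C$
with $D\cdot C\le d+1$. Whether or not $C\subset D$, we get
$\ell\cdot C>0$. Kleiman's criterion finishes the proof.
\end{proof}

\begin{Proposition}\label{prop:strata}
Let $\cX$ be of type {\rm(1)} or {\rm(2)}, with $V(B)\le V$. Then there
is a compatible system of ample line bundles on the normalized strata
of $X_0$ whose degrees are bounded in terms of $n$ and $V$.
\end{Proposition}

\begin{proof}
In type (1), Theorem~\ref{thm:trop} leaves finitely many possibilities
for $B$. Choose one polarization on each of them.

Now let $\cX$ be of type (2), with polarization $L$. By
Theorem~\ref{thm:trop} we may fix the dual complex and all the numbers
$Y_i\cdot\rho$, where $\rho$ runs over the one-dimensional strata. These
data determine the degree on each $\rho\subset Z$ of each boundary
component of each stratum $Z$.

Let $P_Z\subset N^1(Z)_\Q$ be the span of the components $D_j$ of
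$D_Z$. By hypothesis, $P_Z$ contains the restrictions of $L$ and of all
the $\cO(Y_i)$. It follows that restriction maps $P_Z$ into $P_{D_j}$.
Indeed, $D_i|_{D_j}$ is supported on the boundary of $D_j$ for
$i\ne j$, and $D_j|_{D_j}$ is the restriction of some $\cO(Y_k)$.

We claim that a class $\ell\in P_Z$ is determined by its degrees on the
$\rho\subset Z$. This is clear when $d=\dim Z$ is $1$. Let $d\ge2$, and
suppose that all these degrees vanish. By induction $\ell|_{D_j}=0$ for
all $j$. Hence $\ell\cdot\ell'\cdot L^{d-2}=0$ for all $\ell'\in P_Z$.
Taking $\ell'=L$ and $\ell'=\ell$, the Hodge index theorem gives
$\ell=0$.

Let $P$ be the space of rational vectors $(k_\rho)$ whose restriction to
each stratum $Z$ is the degree vector of some $\ell_Z\in P_Z$. This
space depends only on the fixed data. By the claim, the classes
$\ell_Z$ are unique and compatible with restriction.

By Lemma~\ref{lem:ample} and induction on dimension, all the $\ell_Z$
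are ample exactly when
\begin{itemize}
\item[--] $k_\rho>0$ for all $\rho$, and
\item[--] $\ell_Z\cdot C>0$ for all $Z$ and all curves $C\subset Z$
  with $C\not\subset D_Z$ and $D_Z\cdot C\le n+1$.
\end{itemize}
The linear form on $P$ defined by such a curve depends only on $Z$ and
on the integers $D_j\cdot C$. These are nonnegative, with sum at most
$n+1$. The conditions above therefore cut out one of finitely many
rational cones in $P$, and the list of cones depends only on the fixed
data. The cone belonging to $\cX$ is nonempty, as it contains the degree
vector of $L$.

Choose one point in each nonempty cone of the list. Scale it so that
each $\ell_Z$ is an integral combination $\sum c_jD_j$. The coefficients
$c_j$ can be chosen using only the fixed data. The resulting line
bundles are numerically compatible, hence compatible by~(\ref{def:ss}).
Their degrees are computed by the recursion
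\[
\ell_Z^{\,d}=\sum_j c_j\,\ell_{D_j}^{\,d-1},
\]
so they take finitely many values.
\end{proof}

\begin{Theorem}\label{thm:vol}
Let $\cX$ be a degeneration of Calabi-Yau $n$-folds of type {\rm(1)} or
{\rm(2)}, with $V(B)\le V$. For small $t$, the fiber $X_t$ has an ample
line bundle whose degree is bounded in terms of $n$ and $V$.
\end{Theorem}

\begin{proof}
The fiber $X_0$ is semi-log canonical, hence Du Bois. The numbers
$h^i(X_t,\cO_{X_t})$ are therefore constant near $t=0$~\cite{KK}. Thus
$H^2(X_0,\cO_{X_0})=0$, and $H^2(B,\C)=0$ by~(\ref{def:toric})(iii).

It follows that $H^2(B,\C^*)$ is finite. Its order $e$ is bounded,
since there are finitely many cell complexes $B$.
By~(\ref{def:toric})(iv), the $e$-th power of the system in
Proposition~\ref{prop:strata} comes from a line bundle $H_0$ on $X_0$.
It is ample, and $H_0^n$ is bounded.

Shrink the disc so that $\cX$ retracts onto $X_0$ and
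$R^2f_*\cO_\cX=0$. Then $H^2(\cX,\cO_\cX)=0$. By the exponential
sequence there is a line bundle $H$ on $\cX$ with
$c_1(H|_{X_0})=c_1(H_0)$. Ampleness is numerical and open in families,
so $H$ is ample on $X_t$ for small $t$. By flatness its degree there is
$H_0^n$.
\end{proof}

\section{An estimate from Hodge theory}\label{sec:three}

It remains to bound $V(B)$ by $\kappa(\cX)$. The argument uses the
familiar volume asymptotics of a maximal
degeneration~\cite{KS},~\cite{BJ}. We only need an inequality, and this
can be obtained near the zero-dimensional strata.

\begin{Proposition}\label{prop:kappa}
If $\cX$ is of type {\rm(1)} or {\rm(2)}, then $N^n\ne0$ and
$V(B)\le\kappa(\cX)$.
\end{Proposition}

\begin{proof}
All fibers have trivial dualizing sheaf. After shrinking the disc we
may therefore choose a generator $\Omega$ of $\omega_{\cX/\Delta}$. Put
$y=-\log|t|$, and write $|\Omega_t|^2$ for the positive measure
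$|\Omega_t\wedge\overline\Omega_t|$.

Let $\sigma$ be a maximal cell. In the toric
chart~(\ref{def:toric})(ii) we have
\[
\Omega_t=g\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n},
\]
where $g$ is a unit. Let $r_\sigma$ be its value at the point
$X_\sigma$.

The part of $X_t$ in a small neighborhood of $X_\sigma$ contains the
region where $-\log|z|$ lies in $y\sigma$, at distance at least a fixed
constant from the boundary. Over $y$ times any compact subset of the
interior of $\sigma$, the function $g$ tends uniformly to $r_\sigma$.
Choosing these neighborhoods disjoint, we get
\begin{equation}\label{eq:low}
\int_{X_t}|\Omega_t|^2\ \ge\
(1+o(1))\,(4\pi y)^n\sum_\sigma|r_\sigma|^2\vol(\sigma).
\end{equation}
Let $T_\sigma\subset X_t$ be the compact $n$-torus in this region. Then
$\big|\int_{T_\sigma}\Omega_t\big|\to(2\pi)^n|r_\sigma|\ne0$.

Restriction from $H^n(X_t,\Q)$, with its limit mixed Hodge structure, to
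the cohomology of the Milnor fiber at $X_\sigma$ is a morphism of mixed
Hodge structures~\cite{Sai}. This Milnor fiber retracts onto $T_\sigma$,
and its $n$-th cohomology is $\Q(-n)$. So $\int_{T_\sigma}$ is a nonzero
functional that vanishes on $W_{2n-1}$.

The quotient $W_{2n}/W_{2n-1}$ has type $(n,n)$, and $\dim F^n=1$.
Hence this quotient has dimension one. In particular $N^n\ne0$ and
$W_{2n-1}=\ker N^n$. Let $\gamma:H^n(X_t,\Z)\to\Z$ be a surjective
functional vanishing on $W_{2n-1}$. Then
\[
\int_{X_t}N^n\alpha\cup\beta=\pm\,\kappa(\cX)\,\gamma(\alpha)\gamma(\beta).
\]
Each $\int_{T_\sigma}$ is a nonzero integer multiple of $\gamma$. Thus
$(2\pi)^n|r_\sigma|\ge(1+o(1))|\gamma(\Omega_t)|$, and~(\ref{eq:low})
gives
\begin{equation}\label{eq:low2}
\frac{\int_{X_t}|\Omega_t|^2}{|\gamma(\Omega_t)|^2}\ \ge\
(1+o(1))\,\frac{y^n}{\pi^n\,n!}\;V(B).
\end{equation}

We now compute the left side by the nilpotent orbit
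theorem~\cite{Sch}, letting $t\to0$ along a ray. Put
$z=\log t/(2\pi\sqrt{-1})$. Up to a scalar,
\[
[\Omega_t]=e^{zN}\big(\Omega_\infty+O(|t|^\epsilon)\big),
\]
where $\epsilon>0$ and $\Omega_\infty$ spans the limit of $F^n$. We have
$\gamma\circ N=0$ and $\gamma(\Omega_\infty)\ne0$. Since
$|z-\bar z|=y/\pi$, the left side of~(\ref{eq:low2}) is asymptotic to
\[
\frac{(y/\pi)^n}{n!}\cdot
\frac{\big|\int N^n\Omega_\infty\cup\overline\Omega_\infty\big|}
     {|\gamma(\Omega_\infty)|^2}
=\frac{y^n}{\pi^n\,n!}\;\kappa(\cX).
\]
Comparing with~(\ref{eq:low2}) proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The degree bound follows from Proposition~\ref{prop:kappa} and
Theorem~\ref{thm:vol}. Smooth polarized $n$-folds with trivial canonical
class and bounded degree form a bounded family~\cite{KM}, which gives
the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
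In case (a) we have $\kappa(\cY)=\kappa(\cX)$.

In case (b), let $\varphi:H^*(X_t,\Q)\to H^*(Y_t,\Q)$ be the map defined
by the Mukai vector of the kernel. It is an isometry for the Mukai
pairing (see~\cite[\S1]{Cal}). It commutes with monodromy, because the
kernel is defined over $\Delta^*$. The Mukai vector is a universal
rational polynomial in the rank and Chern classes of the kernel and the
Chern classes of the two manifolds. So there is an integer $c=c(n)$ for
which $c\varphi$ is integral.

By the monodromy theorem and Poincar\'e duality, $N^n$ vanishes on $H^k$
for $k\ne n$. Since $N^n\ne0$ for $\cY$, the same holds for $\cX$.
Choose $\alpha\in H^n(X_t,\Z)$ realizing $\kappa(\cX)$, and let $\beta$
be the component of $\varphi(\alpha)$ in degree $n$. Then
$\varphi(N^n\alpha)=N^n\beta$. Comparing Mukai pairings gives
\[
\Big|\int_{Y_t}N^n\beta\cup\beta\Big|
=\Big|\int_{X_t}N^n\alpha\cup\alpha\Big|=\kappa(\cX).
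\]
As $c\beta$ is integral, $\kappa(\cY)\le c^2\kappa(\cX)$. In both cases
Theorem~\ref{thm:main} applies.
\end{proof}

\para
We expect every semistable maximal degeneration of Calabi-Yau manifolds
with bounded $\kappa$ to have birationally bounded fibers.
Theorem~\ref{thm:trop}(2) and the proof of
Proposition~\ref{prop:kappa} hold in that generality. The missing step
is Proposition~\ref{prop:strata}. In general a stratum has divisor
classes that its one-dimensional strata do not detect, and the gluing
may identify these classes in infinitely many ways. To extend
Corollary~\ref{cor} to all partners, one would also have to allow
singular minimal models and bound the base change that makes their
central fibers reduced.

\begin{thebibliography}{99}\small

\bibitem{AT} M.~Anel, B.~To\"en, D\'enombrabilit\'e des classes
d'\'equivalences d\'eriv\'ees de vari\'et\'es alg\'ebriques,
J.~Algebraic Geom. 18 (2009).

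\bibitem{BC} L.~Borisov, A.~C\u ald\u araru, The Pfaffian-Grassmannian
derived equivalence, J.~Algebraic Geom. 18 (2009).

\bibitem{BCP} L.~Borisov, A.~C\u ald\u araru, A.~Perry, Intersections of
two Grassmannians in $\pj^9$, J.~Reine Angew. Math. 760 (2020).

\bibitem{BJ} S.~Boucksom, M.~Jonsson, Tropical and non-Archimedean
limits of degenerating families of volume forms, J.~\'Ec. polytech.
Math. 4 (2017).

\bibitem{Cal} A.~C\u ald\u araru, Non-birational Calabi-Yau threefolds
that are derived equivalent, arXiv preprint, January 2006.

\bibitem{DL} J.~Dai, G.~Liu, Holomorphic functions, limits and
deformation finiteness for noncollapsed K\"ahler manifolds,
arXiv:2612.26793.

\bibitem{EFGMS} P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri, R.~Svaldi,
Boundedness of some fibered K-trivial varieties, preprint, 2025.

\bibitem{FS} R.~Friedman, F.~Scattone, Type III degenerations of K3
surfaces, Invent. Math. 83 (1986).

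\bibitem{Gro} M.~Gross, A finiteness theorem for elliptic Calabi-Yau
threefolds, Duke Math. J. 74 (1994).

\bibitem{GS} M.~Gross, B.~Siebert, Mirror symmetry via logarithmic
degeneration data I, J.~Differential Geom. 72 (2006).

\bibitem{Kaw} Y.~Kawamata, D-equivalence and K-equivalence,
J.~Differential Geom. 61 (2002).

\bibitem{Kol} J.~Koll\'ar, {\em Singularities of the minimal model
program}, Cambridge Univ. Press, 2013.

\bibitem{KK} J.~Koll\'ar, S.~Kov\'acs, Log canonical singularities are
Du Bois, J.~Amer. Math. Soc. 23 (2010).

\bibitem{KM} J.~Koll\'ar, T.~Matsusaka, Riemann-Roch type inequalities,
Amer. J. Math. 105 (1983).

\bibitem{KX} J.~Koll\'ar, C.~Xu, The dual complex of Calabi-Yau pairs,
Invent. Math. 205 (2016).

\bibitem{KS} M.~Kontsevich, Y.~Soibelman, Affine structures and
non-Archimedean analytic spaces, in {\em The unity of mathematics},
Birkh\"auser, 2006.

\bibitem{Kuz} A.~Kuznetsov, Homological projective duality for
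Grassmannians of lines, arXiv:math/0610957.

\bibitem{LZ} J.~Lagarias, G.~Ziegler, Bounds for lattice polytopes
containing a fixed number of interior points in a sublattice, Canad. J.
Math. 43 (1991).

\bibitem{Les} J.~Lesieutre, Derived-equivalent rational threefolds,
Int. Math. Res. Not. (2015).

\bibitem{Li} M.-L.~Li, Boundedness of Calabi-Yau threefolds I, II,
arXiv:2612.42527, arXiv:2612.44207.

\bibitem{MM} R.~Miranda, D.~Morrison, The minus one theorem, in {\em The
birational geometry of degenerations}, Birkh\"auser, 1983.

\bibitem{Mor} S.~Mori, Threefolds whose canonical bundles are not
numerically effective, Ann. of Math. 116 (1982).

\bibitem{NXY} J.~Nicaise, C.~Xu, T.~Y.~Yu, The non-archimedean SYZ
fibration, Compos. Math. 155 (2019).

\bibitem{OR} J.~C.~Ottem, J.~V.~Rennemo, A counterexample to the
birational Torelli problem for Calabi-Yau threefolds, J.~London Math.
Soc. 97 (2018).

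\bibitem{Sai} M.~Saito, Mixed Hodge modules, Publ. Res. Inst. Math. Sci.
26 (1990).

\bibitem{Sch} W.~Schmid, Variation of Hodge structure: the singularities
of the period mapping, Invent. Math. 22 (1973).

\bibitem{Vor} G.~Voronoi, Nouvelles applications des param\`etres
continus \`a la th\'eorie des formes quadratiques, deuxi\`eme m\'emoire,
J.~Reine Angew. Math. 134 (1908), 136 (1909).

\bibitem{Wil} P.~M.~H.~Wilson, Boundedness questions for Calabi-Yau
threefolds, J.~Algebraic Geom. 30 (2021).

\end{thebibliography}

\end{document}
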